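\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,fullpage,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{ltheorem}{Theorem}
\renewcommand{\theltheorem}{\Alph{ltheorem}}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\diag}{diag}
\newcommand{\CC}{\mathbf C}\newcommand{\QQ}{\mathbf Q}
\newcommand{\RR}{\mathbf R}\newcommand{\ZZ}{\mathbf Z}
\renewcommand{\AA}{\mathbf A}\newcommand{\Qb}{\overline{\QQ}}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}\newcommand{\cO}{\mathcal O}
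\newcommand{\cS}{\mathcal S}\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}\newcommand{\sD}{\mathscr D}
\newcommand{\fh}{\mathfrak h}\newcommand{\fS}{\mathfrak S}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\hk}{\widehat\kappa}\newcommand{\he}{\widehat\eta}

\title[Non-ordinary $p$-adic $L$-functions]{Eisenstein cohomology and non-ordinary $p$-adic $L$-functions for $\GSp_4\times\GL_m$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct cyclotomic $p$-adic $L$-functions for $\GSp_4\times\GL_m$, for every $m$, at primes where the $\GSp_4$ representation need not be ordinary. The method applies to $\GL_n\times\GL_m$ with $nm$ even, in regular weight, with no self-duality or interlacing hypothesis. If one factor is ordinary, we obtain the conjectured order of growth under an explicit condition on the weights or on the slope. If neither is ordinary, we treat slopes which are small compared with the weights.
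\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}

Loeffler, Pilloni, Skinner and Zerbes \cite[Theorems A and B]{LPSZ} attach $p$-adic measures to the $L$-functions of $\GSp_4\times\GL_m$ for $m=1$ and $m=2$, assuming that the $\GSp_4$ representation is Klingen-ordinary. The conjectures of Coates--Perrin-Riou and Panchishkin \cite{CPR,Pa} predict a result for every $m$ and at non-ordinary primes. The critical values should be the moments of a distribution, whose order of growth is the distance between a Newton polygon and a Hodge polygon.

For $m\le2$ the ordinarity assumption has since been relaxed \cite{BDW,LZ,GR}. For general $m$, we know of no integral formula for the degree $4m$ $L$-function alone which has a cohomological meaning. However, this $L$-function is one factor of a Rankin--Selberg period of two Eisenstein series on $\GL_N\times\GL_{N-1}$. In this paper we interpolate that period, and remove the other factors while keeping control of the growth.

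\subsection{Our results}

Fix a prime $p$ and an isomorphism $\CC\cong\Qb_p$. We call a cuspidal automorphic representation $\pi$ of $\GL_n(\AA_\QQ)$ \emph{cohomological} if $\pi$ or $\pi|\det|^{1/2}$ is regular algebraic. Its infinitesimal character is then a sequence $a_1>\dots>a_n$ in $\frac12\ZZ$, with integral differences and with $a_i+a_{n+1-i}$ independent of $i$. We call the $a_i$ the \emph{exponents} of $\pi$, and the intervals $(a_{i+1},a_i)$ its \emph{gaps}. It has \emph{regular weight} if every gap has width at least $2$.

A \emph{refinement} of $\pi$ is a tuple $(\alpha_1,\dots,\alpha_n)$ of smooth characters of $\QQ_p^\times$ such that $\pi_p$ is a quotient of its normalised induction from the lower-triangular Borel subgroup. For unramified $\pi_p$, this is an ordering of the Satake parameters. The \emph{slope} at the $i$-th gap is
\[ h_i(\pi)=\sum_{r\le i}\big(a_r+v_p(\alpha_r(p))\big)\ \ge 0, \]
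and $h_0(\pi)=h_n(\pi)=0$. The refinement is \emph{ordinary} if all its slopes vanish.

Let $\Pi$ be a unitary cuspidal representation of $\GSp_4(\AA_\QQ)$ satisfying the standing assumptions of \cite{LPSZ}, apart from ordinarity. Thus $\Pi$ is globally generic, non-CAP, unramified at $p$, and cohomological of weight $(r_1,r_2)$ with $r_1\ge r_2\ge1$. Let $\alpha_{\mathrm{Kl}}$ be \emph{any} eigenvalue of the normalised Klingen operator $\cU_{p,\mathrm{Kl}}$ of \cite[\S5.5]{LPSZ}.

\begin{ltheorem}\label{thmA}
Let $m\ge1$. Let $\sigma$ be a unitary cohomological cuspidal representation of $\GL_m(\AA_\QQ)$ of regular weight, with exponents $b_1>\dots>b_m$ and an ordinary refinement. Let $\delta$ be the least width of its gaps ($\delta=\infty$ if $m=1$), and suppose $d=r_1-r_2-(b_1-b_m)\ge0$. Assume that
\[ d<\delta\qquad\text{or}\qquad m\,v_p(\alpha_{\mathrm{Kl}})<\delta-1. \]
Then there are $\Omega^\pm\in\CC^\times$ and a distribution $\mu$ on $\ZZ_p^\times$ of order $m\,v_p(\alpha_{\mathrm{Kl}})$ such that
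\[ \int_{\ZZ_p^\times}x^j\chi(x)\,\mathrm d\mu=(-1)^{jm}R_p(x^j\chi)\,\frac{\Lambda(\Pi\otimes\sigma\otimes\chi^{-1},\frac{1-d}2+j)}{\Omega^{\pm}}\ \in\Qb \]
for all $0\le j\le d$ and all Dirichlet characters $\chi$ of $p$-power conductor. Here $\pm=(-1)^j\chi(-1)$, and $R_p$ is the factor \eqref{eq:Rp}.
\end{ltheorem}

Throughout, $\Lambda$ denotes the completed $L$-function, with all its Euler factors, and ``order $h$'' means order at most $h$. There is no condition on the ramification away from $p$.

To state the general result, let $\pi$ and $\sigma$ be cohomological cuspidal representations of $\GL_n$ and $\GL_m$, with $nm$ even. Let $a_i,b_k$ be their exponents, normalised by a twist so that $a_i+b_k\in\frac12+\ZZ$, and let $(\alpha_i),(\beta_k)$ be refinements. The point $\frac12+j$, for $j\in\ZZ$, is critical if $a_i+b_k+j$ and $a_{n+1-i}+b_{m+1-k}+j$ have opposite signs for all $i,k$. These $j$ form an interval $J=J(\pi,\sigma)$, which we assume non-empty. The set $\cY=\{(i,k):a_i+b_k+j>0\}$ does not depend on $j\in J$.

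For $\kappa=x^j\chi$ with $j\in J$, let $\hk$ be the Hecke character with $L(\hk,s)=L(\chi^{-1},s+j)$, and put
\begin{align}
R_p(\kappa)&=\Big[L(\pi_p\times\sigma_p\otimes\hk_p,s)\prod_{(i,k)\in\cY}\gamma(\alpha_i\beta_k\hk_p,\psi_p,s)\Big]^{-1}\Big|_{s=1/2},\label{eq:Rp}\\
\cL(\pi,\sigma)(\kappa)&=(\sqrt{-1})^{jnm/2}\,R_p(\kappa)\,\Lambda(\pi\times\sigma\otimes\hk,\tfrac12).\label{eq:L}
\end{align}
A distribution $\mu$ \emph{interpolates $\cL(\pi,\sigma)$ on} an interval $I\subseteq J$ if there are $\Omega^\pm\in\CC^\times$ such that $\cL(\pi,\sigma)(\kappa)/\Omega^{\kappa(-1)}$ is algebraic and equal to $\int\kappa\,\mathrm d\mu$ whenever $j\in I$. The conjectured order of growth is
\[ h=\sum_{(i,k)\in\cY}\big(a_i+b_k+v_p(\alpha_i\beta_k(p))\big). \]
A gap of $\pi$ is \emph{empty} if it contains none of the numbers $-b_k-j$, and symmetrically for $\sigma$. Let $\delta_\pi$ and $\delta_\sigma$ be the least widths of their empty gaps ($\infty$ if there are none). Let $h^\circ$ be the sum of the slopes at all the empty gaps of $\pi$ and $\sigma$.

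\begin{ltheorem}\label{thmB}
Suppose that $\delta_\pi\ge2$, and that $\sigma$ is ordinary and of regular weight. Let $I\subseteq J$ be an interval. If $|I|\le\delta_\sigma$, or if $h<\delta_\sigma-1$, then there is a distribution of order $h$ interpolating $\cL(\pi,\sigma)$ on $I$.
\end{ltheorem}

\begin{ltheorem}\label{thmC}
Suppose that $\pi$ and $\sigma$ have regular weight, neither being assumed ordinary, and that
\[ h+2h^\circ<|J|,\qquad h+3h^\circ<\min(\delta_\pi,\delta_\sigma)-1. \]
Then there is a distribution of order $h+h^\circ$ interpolating $\cL(\pi,\sigma)$ on $J$.
\end{ltheorem}

Given the periods, such a distribution is unique when its order is less than the length of the interval. This is always so in Theorem \ref{thmC}, whose hypotheses hold for fixed slopes as soon as the gaps and the critical interval are long enough. Taking $m=1$ in Theorem \ref{thmB} gives the conjectured growth bound for the standard $L$-function of $\GL_{2k}$ in regular weight, at any finite slope and without a Shalika model.

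The statement one would most like is that a distribution of order $h$ interpolating $\cL(\pi,\sigma)$ on all of $J$ always exists. We have not proved this. The regularity assumptions provide non-vanishing of auxiliary $L$-values, and the other restrictions arise because we cannot bound non-ordinary families of Eisenstein classes. We also do not identify the periods $\Omega^\pm$, or prove that $\mu\ne0$ when $|J|=1$.

\subsection{Outline of the construction}

We fill the empty gaps of $\pi$ and $\sigma$ with sums $\pi^\flat$ and $\sigma^\flat$ of characters and ordinary CM forms. Then $\pi\boxplus\sigma^\flat$ and $\sigma\boxplus\pi^\flat$ live on groups of adjacent ranks and have interlacing exponents. In \S\ref{sect:eis} we describe their cohomology classes, and make the period converge using a Hecke operator at one auxiliary prime.

In \S\S\ref{sect:fam}--\ref{sect:int} we interpolate the period. For Theorem \ref{thmB}, the class containing $\pi$ is held fixed, and only the ordinary class containing $\sigma$ moves. The denominators of the moving class are then bounded functions, so they do not affect the growth.

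In \S\ref{sect:final} we remove the unwanted factors. Twisting the auxiliary forms translates the zeros of these factors across weight space, which shows that the quotient has no poles. For Theorem \ref{thmC} the unwanted factors are themselves unbounded, and we control them by Theorem \ref{thmB}.

\subsection{Relation to other work}

For $m=1$, Theorem \ref{thmA} overlaps with results for representations with Shalika models \cite{DJR,BDW}. For $m=2$ it overlaps with \cite{LPSZ,LZ,GR}, and it does not contain them: they allow non-ordinary $\sigma$ and weight one, and the last two treat families. The new cases of Theorem \ref{thmA} are those with $m\ge3$. Other weight ranges for $\GSp_4\times\GL_2$ are studied in \cite{ZL}. For Rankin--Selberg products with interlacing weights, see \cite{KMS,Ja,LS} for $\GL_n\times\GL_{n-1}$, and \cite{DL} for $\GL_n\times\GL_n$ over CM fields.

The use of an Eisenstein class in a Rankin--Selberg period to construct $p$-adic $L$-functions is due to Mahnkopf \cite{Ma}. It was developed for $\GL_3$ by Loeffler--Williams \cite{LW} and, in finite slope, by Dimitrakopoulou--Rockwood \cite{DR}. From Chen \cite{Ch} we take the idea of cancelling unknown periods against those of other representations with the same infinity type. Open-orbit test vectors are used as in Liu--Sun \cite{LS}, and our relative classes generalise the partial modular symbols of Stevens \cite{St}. We rely on local theorems of Li--Liu--Su--Sun \cite{LLSS} and Jin--Liu--Sun \cite{JLS}.

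\section{Preliminaries: distributions and $L$-values}

\subsection{Characters}

Let $\psi$ be the character of $\AA/\QQ$ with $\psi_\infty(x)=e^{-2\pi\sqrt{-1}x}$. For $\kappa=x^j\chi$ we have $\hk_v(v)=\kappa(v)^{-1}$ at primes $v\ne p$, while $\hk_p(p)=p^{-j}$ and $\hk_p|_{\ZZ_p^\times}=\chi$. The first formula defines $\hk_v$ for any continuous $\kappa$.

It suffices to treat characters with $\kappa(-1)=1$, since the others are reached by twisting $\pi$. So we put $\Gamma=\ZZ_p^\times/\{\pm1\}$. Its space of characters $\cW$ is a finite union of open discs. We write $\cX(I)$ for the set of $x^j\chi\in\cW$ with $j\in I$. ``Almost all'' means all but finitely many, and a \emph{line} is a one-dimensional $\Qb$-subspace of $\CC$.

\subsection{Distributions}

Let $\sD_h$ be the space of distributions of order $h$ on $\Gamma$ with values in some finite extension of $\QQ_p$, viewed as analytic functions on $\cW$. Such a function is \emph{non-degenerate} if it is non-zero on every component. The ring $\sD_0$ of measures is a finite product of principal ideal domains, whose maximal ideals are the points of $\cW$. In particular, a non-degenerate measure has finitely many zeros. We use the following standard facts \cite{AV,Vi,Co}.

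\begin{enumerate}[(D1)]
\item We have $\sD_h\sD_{h'}\subseteq\sD_{h+h'}$, and $\sD_h$ is stable under translations of $\cW$. If $F\in\sD_h$, $G$ is non-degenerate and $F/G$ is analytic, then $F/G\in\sD_h$.
\item If $h<|I|$, an element of $\sD_h$ vanishing at almost all points of $\cX(I)$ is zero.
\item Let $F$ be a function on $\cX(I)$. Suppose that for each $k$ there is a measure of norm $O(p^{kh})$, over a fixed finite extension of $\QQ_p$, which agrees with $F$ at all $x^j\chi\in\cX(I)$ of conductor dividing $p^k$. Then $F$ extends to an element of $\sD_h$.
\end{enumerate}

The last part of (D1) follows from multiplicativity of Gauss norms. The hypothesis of (D3) gives the usual admissibility bounds on locally polynomial functions of degree $<|I|$. If $h\ge|I|$, one extends by zero on the remaining elements of the wavelet basis of \cite[\S I.5]{Co}.

\subsection{Non-central values}

A refinement is a monodromy-stable flag in the Weil--Deligne representation. So the product of $\gamma$-factors in \eqref{eq:Rp} is the $\gamma$-factor of a subrepresentation of the tensor product, and $R_p(\kappa)$ is finite.

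The interval $J$ is symmetric about $-\frac12(a_1+a_n+b_1+b_m)$. We call $j\in J$ \emph{non-central} if it is not this midpoint.

\begin{lemma}\label{lem:nv}
If $j\in J$ is non-central, then $\cL(\pi,\sigma)(\kappa)\ne0$ for almost all $\kappa\in\cX(\{j\})$.
\end{lemma}

\begin{proof}
In the unitary normalisation the point lies outside the open critical strip. So the completed $L$-value is non-zero, by \cite{JS,Sh} and the functional equation. Also $R_p(\kappa)\neq0$ once all the $\alpha_i\beta_k\hk_p$ are ramified.
\end{proof}

\subsection{Elementary representations}

Fix an imaginary quadratic field in which $p$ splits. A cohomological cuspidal representation is \emph{elementary} if it is a character of $\GL_1$, or is induced from a Hecke character of this field. Elementary representations have ordinary refinements, which we always use, and they exist with any prescribed exponents. The Archimedean parameter of any cohomological $\pi$ is that of a sum $\pi^0$ of elementary representations, with exponents $\{a_i,a_{n+1-i}\}$.

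\begin{lemma}\label{lem:elem}
Let $\theta,\theta'$ be elementary, not both characters, with $J=J(\theta,\theta')\ne\varnothing$. Then $\cL(\theta,\theta')$ is the restriction to $\cX(J)$ of a non-degenerate measure, and its values lie in a line.
\end{lemma}

\begin{proof}
The tensor product is a sum of one or two induced representations. By criticality, each has its two exponents on opposite sides of $-j$. So each is a twist of an ordinary CM newform of weight at least $2$, and $\cY$ selects its ordinary character. Thus \eqref{eq:L} is a product of the usual interpolation formulae for these newforms, and existence and algebraicity follow from \cite[Chapter I]{MTT}. Almost all twists of a critical value of a newform by characters of $p$-power conductor are non-zero, by \cite{Ro} and Lemma \ref{lem:nv}.
\end{proof}

\subsection{An auxiliary prime}

\begin{lemma}\label{lem:ell}
If $n=m$, there are infinitely many primes $\ell$ at which the multisets of Satake parameters of $\pi$ and $\sigma^\vee$ are not proportional.
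\end{lemma}

\begin{proof}
Otherwise $\pi\times\pi^\vee$ and $\sigma\times\sigma^\vee$ have the same Euler factors almost everywhere. By the functional equations, the quotient of their Archimedean $\gamma$-factors is then a finite product of rational functions of $v^{-s}$, for distinct primes $v$. Such a product has either no zeros and poles, or infinitely many non-real ones. Our quotient has only real zeros and poles, so it has none.

Since $n$ is even, the first Archimedean $\gamma$-factor is, up to a constant and a factor depending only on $n$,
\[ \prod_{i<k}\Gamma_\CC(1-s+a_i-a_k)/\Gamma_\CC(s+a_i-a_k). \]
Its poles determine the multiset of differences $a_i-a_k$. Hence $a_1-a_n=b_1-b_n$. This is impossible, because $a_1+b_n+j$ and $a_n+b_1+j$ have opposite signs for $j\in J$.
\end{proof}

\section{Eisenstein cohomology in the bottom degree}\label{sect:eis}

\subsection{Nested sums}

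Let $G=\GL_N$, $K_\infty=\RR_{>0}\SO_N(\RR)$ and $X_K=G(\QQ)\backslash G(\AA)/K_\infty K$. We write $H^*(X,-)$ for the direct limit of the cohomology over $K$. At a level which is not neat, we work at a neat normal level and take invariants after inverting $p$.

\begin{definition}
A \emph{nested sum} is a formal sum $\cE=\pi_1\boxplus\dots\boxplus\pi_c$ of cohomological cuspidal representations, of total rank $N$, with the following properties. Their exponents form a strictly decreasing sequence $x_1>\dots>x_N$ in $\frac{N-1}2+\ZZ$, and $x_r$ and $x_{N+1-r}$ belong to the same summand for every $r$.
\end{definition}

At most one summand has odd rank. No summand is a twist of another, since the differences between their largest and smallest exponents are distinct.

Order the summands so that the means of their exponents are non-increasing, and let $\cE_v$ be the normalised induction of $\bigotimes\pi_{i,v}$ from the upper-triangular parabolic. Let $V$ be the algebraic representation of highest weight $\lambda=(x_r)-\rho$, and put $q=q_N=\lfloor N^2/4\rfloor$.

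Because the exponents are nested, $\cE_\infty$ is irreducible and generic, and has cohomology with coefficients in $V^\vee$. This cohomology begins in degree $q$. In that degree each character of $\pi_0(G(\RR))$ occurs once if $N$ is even. If $N$ is odd, the cohomology is one-dimensional, with sign given by the central character of $\cE_\infty\otimes V^\vee$. See \cite[\S\S1.1, 2.1]{JLS}.

Below, a subscript $\cE$ denotes the generalised eigenspace for the spherical Hecke operators outside a finite set of primes.

\begin{proposition}\label{prop:eis}\
\begin{enumerate}[(i)]
\item Eisenstein series embed $\bigotimes'\cE_v$ in the space of automorphic forms, with non-zero Whittaker coefficient.
\item We have $H^i(X,V^\vee)_\cE=0$ for $i<q$, and
$H^q(X,V^\vee)_\cE=H^q(\mathfrak g,K_\infty;\cE_\infty\otimes V^\vee)\otimes\cE_{\mathrm f}$.
\item The same vanishing holds for each stratum of the Borel--Serre boundary.
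\end{enumerate}
\end{proposition}

\begin{proof}
(i) For $i\ne k$, the function $\Lambda(\pi_i\times\pi_k^\vee,s)$ is entire, and is non-zero on and to the right of the edge of its critical strip. The normalised local intertwining operators are holomorphic on the closed positive chamber \cite[I.10]{MW89}. So the constant terms, and hence the Eisenstein series, are holomorphic at our point. Distinct Weyl elements contribute distinct cuspidal data to the constant term, so the inducing section can be recovered from it.

The Whittaker coefficient is a finite product of Jacquet integrals divided by partial $L$-values $L(\pi_i\times\pi_k^\vee,1)$ with $i<k$ \cite{Sh}. These values are finite and non-zero.

(ii) By \cite{Fr}, \cite[Theorems 1.4 and 2.3]{FS} and strong multiplicity one \cite{JS}, the generalised eigenspace is the $(\mathfrak g,K_\infty)$-cohomology of the span of these Eisenstein series and their derivatives. The constant term identifies this span with $\Ind(\bigotimes\pi_i\otimes\Sym\mathfrak a^*)$, where $\mathfrak a$ is the Lie algebra of the centre of the Levi modulo that of $G$. By \cite[III.3.3]{BW}, omitting $\Sym\mathfrak a^*$ tensors the cohomology with $\bigwedge^\bullet\mathfrak a^*$. This does not change it in the lowest degree.

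(iii) By Kostant's theorem, the cohomology of the stratum with Levi $M=\prod\GL_{N_k}$ is built from groups $H^{i-l(w)}(X_M,V_w)$. Such a group contributes only through a distribution of the summands among the factors of $M$. Each resulting sub-sum is nested up to twist, so (ii) gives $i-l(w)\ge\sum q_{N_k}$.

The length $l(w)$ counts the pairs of exponents from different factors which occur in a prescribed order. The symmetry $r\mapsto N+1-r$ shows that $l(w)=\frac12\sum_{k<k'}N_kN_{k'}$. Since at most one $N_k$ is odd, we obtain $i\ge q_N$.
\end{proof}

\subsection{Regularisation}\label{sect:reg}

Let $H=\GL_{N-1}$, embedded in the upper left corner of $G$. Let $\ell\ne p$ be a prime at which $\cE$ is unramified. We identify the spherical Hecke algebra of $H(\QQ_\ell)$ with the symmetric Laurent polynomials in $T_1,\dots,T_{N-1}$.

For each summand $\pi_i$ and each sign, divide the polynomial $\prod_r(T-T_r)$ by $\prod_\alpha(T-\ell^{\pm1/2}\alpha)$, where $\alpha$ runs over the Satake parameters of $\pi_{i,\ell}$. Choose one coefficient of the remainder. A \emph{regularising operator} $\zeta$ is the product of these choices over all $i$ and both signs. There are finitely many such operators.

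Let $\fS$ be the set of non-zero proper subspaces of $\QQ_\ell^N$ which are contained in $\langle e_1,\dots,e_{N-1}\rangle$ or contain $e_N$.

\begin{lemma}\label{lem:const}
Let $\varphi\in\cE$ be spherical at $\ell$, and let $P$ be the stabiliser of a subspace $L\subset\QQ^N$. The constant term of $\zeta\varphi$ along $P$ vanishes at every $g$ with $g_\ell^{-1}L\in\fS$.
\end{lemma}

\begin{proof}
Translating by $G(\QQ)$, we may suppose that $L$ is $\langle e_1,\dots,e_k\rangle$ or $\langle e_{k+1},\dots,e_N\rangle$, and that $g_\ell\in P(\QQ_\ell)H(\QQ_\ell)$. By the Iwasawa decomposition of $H$, we may then take $g_\ell\in P(\QQ_\ell)$.

On the constant term, $\zeta$ acts through its Satake transform for $\GL_k\times\GL_{N-1-k}$. The constant term of $\varphi$ is a sum of eigenfunctions for the spherical Hecke algebra of $\GL_k(\QQ_\ell)$, each with the parameters of a non-empty sub-sum of $\cE$. The square roots of the modulus characters of $P$ and $P\cap H$ differ on $\GL_k$ by $|\det|^{\pm1/2}$. Hence, on each term, one of the remainders above acts as zero.
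\end{proof}

\subsection{Relative classes}

A stratum of the Borel--Serre boundary of $X_K$ is indexed by a flag $(L_i)$ in $\QQ^N$ and an element $g\in G(\AA_{\mathrm f})$. Let $X_K^+$ be the union of $X_K$ and those strata for which $g_\ell^{-1}L_i\in K_\ell\fS$ for all $i$. Put
\[ H^*_+(X_K,-)=H^*(X_K^+,X_K^+\smallsetminus X_K;-). \]
The Hecke operators away from $\ell$ act on these groups.

Let $Y=H(\QQ)\backslash H(\AA)/\SO_{N-1}(\RR)K_H$, which has dimension $q_N+q_{N-1}$. For $g\in G(\AA_{\mathrm f})$ with $g_\ell=1$, and $K_H$ small enough, the map $h\mapsto hg$ induces $\iota:Y\to X_K$.

\begin{proposition}\label{prop:rel}\
\begin{enumerate}[(i)]
\item The map $H^q_+(X_K,V^\vee)_\cE\to H^q(X_K,V^\vee)_\cE$ is injective.
\item For any coefficients, $\iota$ induces a map $H^*_+(X_K,-)\to H^*_c(Y,-)$.
\item Let $\omega$ be a closed $q$-form with coefficients in $\cE$, spherical at $\ell$, and let $K$ fix $\zeta\omega$. Then $\zeta\omega$ defines a class in $H^q_+(X_K,V^\vee)$. Its pullback is represented by the rapidly decreasing form $\iota^*\zeta\omega$.
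\end{enumerate}
\end{proposition}

\begin{proof}
Part (i) follows from Proposition \ref{prop:eis}(iii) and the Mayer--Vietoris spectral sequence for $X_K^+\smallsetminus X_K$.

For (ii), take $h$ in a Siegel set of $H$, and insert the entry $1$ among its diagonal entries according to size. Then $hg$ lies in a Siegel set of $G$ for the flag defined by
\[ e_1,\dots,e_k,\ e_N,\ e_{k+1},\dots,e_{N-1} \]
for some $k$. Every member of this flag is in $\fS$, so $\iota(Y)$ is relatively compact in $X_K^+$. If $h$ leaves all compact sets, some simple root for this flag tends to infinity, at least as fast as a power of $\|h\|$. So $\iota$ is proper, and cochains vanishing near the boundary pull back to compactly supported ones.

For (iii), Lemma \ref{lem:const} and the approximation of automorphic forms by their constant terms \cite[I.2.10--12]{MW95} show that $\zeta\omega$ and its derivatives decrease rapidly towards each stratum of $X_K^+\smallsetminus X_K$. Forms with this property give a fine resolution of the extension by zero of $V^\vee$, by the local argument of \cite[Theorem 5.2]{Bo}. The estimate in (ii) shows that they pull back to rapidly decreasing forms on $Y$.
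\end{proof}

\section{Families of Eisenstein classes}\label{sect:fam}

\subsection{Two kinds of family}

Fix a finite set $S$ of primes different from $p$, and a prime $\ell\notin S\cup\{p\}$. All representations are assumed unramified outside $S\cup\{p\}$, and are equipped with refinements.

\begin{definition}
A \emph{family} over an interval $I$ is a sum $\cE_\kappa=\boxplus_i\,\pi_i\otimes\hk^{e_i}$, with $e_i\in\{0,1\}$, which is nested for $\kappa\in\cX(I)$, the ordering of the exponents being independent of $\kappa$. We require two further conditions.
\begin{enumerate}[(a)]
\item Either all the refinements are ordinary (an \emph{ordinary} family), or all the $e_i$ are equal (a \emph{rigid} family).
\item Summands with the same $e_i$ are in \emph{general position}. That is, $\pi_{i,v}\times\pi_{k,v}$ is irreducible for $v\in S$, and the quotient of any character in the refinement of $\pi_i$ by any character in that of $\pi_k$ is ramified.
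\end{enumerate}
\end{definition}

Let $B=TU$ be the upper-triangular Borel subgroup and $\bar B$ its opposite. List the characters of the refinements in the order of the exponents, giving a character $\xi$ of $T(\QQ_p)$. Let $\nu:T\to\GL_1$ be the product of the coordinates at the positions with $e_i=1$. Then $\cE_\kappa$ has weight $\lambda+j\nu$ for a fixed $\lambda$; we write $V_j$ for the corresponding representation, realised by algebraic induction from $\bar B$. Put $\xi_\kappa=\xi\cdot(\hk_p\circ\nu)$.

The slopes $h_r(\cE)$ are defined as in the introduction, and are independent of $\kappa$. If $\pi_i$ has $r_i$ exponents among the first $r$, then $h_r(\cE)=\sum_ih_{r_i}(\pi_i)$.

Outside a finite subset of $\cW$, empty in the rigid case, all the summands of $\cE_\kappa$ are in general position. Then $\cE_{\kappa,v}$ is irreducible for $v\in S$. If also $\kappa\in\cX(I)$, then $\cE_{\kappa,p}$ is the irreducible generic quotient of $\Ind_{\bar B}^G\xi_\kappa$.

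\subsection{Classical classes}

Let $K^p$ be the level of the new vector at $S$, and maximal elsewhere. Let $K_p$ be the group of matrices which are upper-triangular modulo a large power of $p$, so that $\xi$ defines a character of $K_p$. Let $\cS_\kappa$ be the space of sections of $\Ind_{\bar B}^G\xi_\kappa$ supported on $\bar BK_p$.

Fix a sign occurring in $H^q(\mathfrak g,K_\infty;\cE_{\kappa,\infty}\otimes V_j^\vee)$. The possible signs do not depend on $\kappa$, as $\kappa$ is even. We choose generators of these sign eigenspaces once for each Archimedean representation, compatibly with twisting by powers of $\det$.

To $f\in\cS_\kappa$ we attach the Eisenstein class with the following local Whittaker data: this generator at $\infty$, the Jacquet integral of $f$ at $p$, and the new vector with value $1$ at the identity at every other prime \cite{JPSS81}. This defines
\[ E_\kappa\in\Hom_{K_p}\big(\cS_\kappa,H^q(X,V_j^\vee)^{K^p}\big)=H^q\big(X_K,(\cS_\kappa\otimes V_j)^\vee\big). \]

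Let $t_r=\diag(p,\dots,p,1,\dots,1)$, with $r$ entries $p$, and let $T^+$ be the monoid generated by the $t_r$. We identify sections with functions on $U_0=U(\ZZ_p)$, and let $t^{-1}$ act by $f(u)\mapsto f(tut^{-1})$ for $t\in T^+$. This gives Hecke operators $\cU_t$ on cohomology with the dual coefficients.

\begin{lemma}\label{lem:line}
We have $\cU_tE_\kappa=\varrho(t)E_\kappa$, where $\varrho=\lambda\xi\delta_{\bar B}^{1/2}$, and $v_p(\varrho(t_r))=h_r(\cE)$. The simultaneous eigenspace containing $E_\kappa$, for the $\cU_t$, the spherical Hecke operators and $\pi_0(G(\RR))$, is one-dimensional.
\end{lemma}

\begin{proof}
The first assertion holds because $E_\kappa$ is the restriction of a $G(\QQ_p)$-equivariant map, and $p^j\hk_p(p)=1$.

An eigenvector is determined by its value on the characteristic function of $U_0$. By Casselman's canonical lifting and second adjointness, these values embed in $\Hom_G(\Ind_{\bar B}^G\xi_\kappa,\cE_{\kappa,p})$. This space is one-dimensional, because a principal series has a unique generic constituent. Now use Proposition \ref{prop:eis}(ii) and the uniqueness of new vectors.
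\end{proof}

The $\cU_t$ preserve a lattice at each finite level, so the lemma also shows that slopes are non-negative. The eigenvalues are algebraic, so we may choose $\Omega^\alg_\cE(\kappa)\in\CC^\times$ such that $E_\kappa/\Omega_\cE^\alg(\kappa)$ is defined over $\Qb$.

By Proposition \ref{prop:rel}, $\zeta E_\kappa$ has a unique lift to the eigenspace in $H^q_+$, after shrinking $K_\ell$. We denote the lift by the same symbol. It too becomes algebraic on division by $\Omega_\cE^\alg(\kappa)$.

\subsection{Integral classes}

Let $\cO$ be the ring of integers of a large finite extension of $\QQ_p$, and $R=\cO[[\Gamma]]$. Let $\cC$ be the module of continuous functions $f:K_p\to R$ satisfying
\[ f(\bar bg)=\lambda\xi(\bar b)\,[\nu(\bar b)]\,f(g)\qquad(\bar b\in\bar B\cap K_p). \]
We identify it with the continuous functions $U_0\to R$. After extending scalars, its specialisation at $\kappa\in\cX(I)$ contains $\cS_\kappa\otimes V_j$.

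For $t\in T^+$ we define a submodule $\cA(t)\subseteq\cC$. In the ordinary case, $\cA(t)=\cC$. In the rigid case, $\cA(t)$ consists of those functions which agree on each coset $(tU_0t^{-1})u$ with an element of $V_j\otimes R[1/p]$; as a space of functions on $U_0$, $V_j$ is then independent of $j$.

Since $K_pt^{-1}K_p=\bigsqcup_uK_pt^{-1}u$, the group $K_p$ permutes these cosets. So it preserves $\cA(t)$, and $\cU_t$ defines a map
\[ H^q(X_K,\cA(1)^\vee)\longrightarrow H^q(X_K,\cA(t)^\vee), \]
where the duals are taken over $R$. The same is true for $H^q_+$.

\begin{proposition}\label{prop:fam}
There are a finite set $\cZ_\cE\subset\cW$, a function $\Omega_\cE:\cX(I)\smallsetminus\cZ_\cE\to\CC^\times$, and classes $\Phi_t\in H^q(X_K,\cA(t)^\vee)$ for $t\in T^+$, such that
\[ \Omega_\cE(\kappa)\,\Phi_t(\kappa)=\varrho(t)\,E_\kappa\qquad(\kappa\in\cX(I)\smallsetminus\cZ_\cE) \]
on the sections where both sides are defined. The same holds for $H^q_+$ and $\zeta E_\kappa$, with $\cZ_\cE$ and $\Omega_\cE$ independent of $\zeta$. For a rigid family, $\cZ_\cE$ is empty and both $\Omega_\cE$ and $\Omega^\alg_\cE$ may be taken constant.
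\end{proposition}

\begin{proof}
It suffices to construct $\Phi_1$ and to put $\Phi_t=\cU_t\Phi_1$. For a rigid family with all $e_i=0$, take an integral multiple of the classical class. If all $e_i=1$, multiply it by the class in $H^0$ which interpolates the characters $\hk\circ\det$.

For an ordinary family we use Hida's argument \cite{Hi}. Let $t=\prod t_r$. The module $\cC^\vee$ is profinite, and cohomology is computed by a finite complex, so the ordinary projector $e$ for $\cU_t$ exists. Modulo any open ideal of $R$, each element of $\cC$ becomes constant on $U_0$ after applying a high power of $t^{-1}$. This has two consequences.

First, the ordinary cohomology with coefficients in $\cC^\vee$ modulo a maximal ideal is finite. So each $eH^i(X_K,\cC^\vee)$ is finitely generated over $R$. Secondly, after specialising at $\kappa\in\cX(I)$, restriction to the locally algebraic sections of a large finite level is an isomorphism on ordinary parts.

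For almost all $\kappa$, the module $eH^{q+1}(X_K,\cC^\vee)$ has no torsion at $\kappa$. Then $eH^q(X_K,\cC^\vee)[1/p]$ specialises to the classical ordinary cohomology. Forming simultaneous kernels of endomorphisms of a finite $R[1/p]$-module also commutes with specialisation at almost all points. The Hecke eigenvalues of $E_\kappa$ lie in $R[1/p]$, so by Lemma \ref{lem:line} the corresponding eigenmodule has rank one on each component. Choose an integral element $\Phi_1$ which is non-torsion on each component.

The same reasoning applies to $H^q_+$. The coefficients of $\zeta$ lie in $R[1/p]$, and $\zeta\Phi_1$ lifts to the eigenspace in $H^q_+$ at almost all points of $\cX(I)$. So it lifts after multiplication by a non-degenerate element of $R$. We absorb the product of these elements, over all $\zeta$, into $\Phi_1$. The lifts specialise correctly by Proposition \ref{prop:rel}(i). Finally, $\cZ_\cE$ is the set of all points excluded so far.
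\end{proof}

\section{Integral formulae for $L$-functions and their interpolation}\label{sect:int}

\subsection{Statement}

Let $\cE$ and $\cF$ be families over $I$ on $G=\GL_N$ and $H=\GL_{N-1}$, using Whittaker models for $\psi$ and $\psi^{-1}$ respectively. Suppose that their exponents \emph{interlace}:
\begin{equation}\label{eq:inter}
x_1>-y_{N-1}>x_2>\dots>-y_1>x_N\qquad\text{for all }\kappa=x^j\chi\in\cX(I).
\end{equation}
Let $\epsilon_1,\dots,\epsilon_{2N-1}$ be the coefficients of $j$ in the terms of \eqref{eq:inter}. Each gap of $\cE$ or $\cF$ corresponds to three consecutive terms. We call the gap \emph{active} if their three coefficients are not all equal. Let $\fh$ be the sum of the slopes of $\cE$ and $\cF$ at their active gaps.

Write $\pi_i\otimes\hk^{e_i}$ and $\pi'_k\otimes\hk^{e'_k}$ for the summands. Each such pair is critical at $\frac12$, and its ranks have even product. So we may put
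\[ \cL(\cE,\cF)(\kappa)=\prod_{i,k}\cL(\pi_i,\pi'_k)(\kappa^{e_i+e'_k}). \]
Consider the following condition on a point $\kappa\in\cW$.
\begin{itemize}
\item[$(*)$] For each $i$ and each sign, the multiset of Satake parameters of $\pi_{i,\ell}\otimes\hk_\ell^{e_i}|\cdot|^{\pm1/2}$ is not contained in that of $\cF_{\kappa,\ell}^\vee$.
\end{itemize}

\begin{theorem}\label{thm:key}
Choose the signs as in \S\ref{sect:local}, and let $\cZ=\cZ_\cE\cup\cZ_\cF$. There is a function $A:I\to\CC^\times$, depending only on the Archimedean components and the $\epsilon_s$, such that the following hold for every $\kappa_0\notin\cZ$ satisfying $(*)$.
\begin{enumerate}[(i)]
\item There are a non-degenerate $f\in\sD_0$ with $f(\kappa_0)\ne0$, and $P\in\sD_\fh$, such that
\[ f\cdot\cL(\cE,\cF)=A\,\Omega_\cE\,\Omega_\cF\cdot P\qquad\text{on }\cX(I)\smallsetminus\cZ. \]
\item If $\kappa_0\in\cX(I)$, then $\cL(\cE,\cF)/(A\,\Omega^\alg_\cE\Omega^\alg_\cF)$ is algebraic at $\kappa_0$.
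\end{enumerate}
\end{theorem}

For the rest of this section, $\bar B$, $U_0$, $K_p$, $\xi$, $\lambda$, $\nu$ and $\varrho$ refer to the product $G\times H$.

\subsection{Two local results}\label{sect:local}

We write $Z_v(s)$ for the local Rankin--Selberg integral of \cite{JPSS83}.

At $\infty$, condition \eqref{eq:inter} gives an $H$-invariant pairing between the two coefficient systems. Together with $Z_\infty(s)/L_\infty(s)$ at $s=\frac12$, it defines a pairing between the Archimedean cohomology groups in degrees $q_N$ and $q_{N-1}$. This pairing is non-zero for all generic cohomological representations \cite[Theorem 1.6(b)]{JLS}. The family of odd rank has only one sign. For the other family, we use the unique sign on which the pairing is non-zero; it depends only on $N$ and on the first sign.

At $p$, the group $H$ has an open orbit on $\bar B\backslash(G\times H)$, with trivial stabiliser. There is a representative $z\in(G\times H)(\ZZ)$ such that, for a section $f$ of $\Ind_{\bar B}(\chi_1,\dots,\chi_N;\chi'_1,\dots,\chi'_{N-1})$ supported in this orbit,
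\begin{equation}\label{eq:llss}
\int_{H(\QQ_p)}f(zh)\,|\det h|^{s-1/2}\,\mathrm dh=\varepsilon\prod_{i+k\le N}\gamma(\chi_i\chi'_k,\psi_p,s)\cdot Z_p(s,W_f).
\end{equation}
Here $W_f$ is the Jacquet integral of $f$, and $\varepsilon$ is a fixed monomial in the $\chi_i(-1)$ and $\chi'_k(-1)$. This is \cite[Theorem 1.6]{LLSS}. The support condition makes the left side entire in the characters, so the identity holds for all of them.

\subsection{A test section}

For $g=(g_1,g_2)\in G\times H$ and $0\le s\le2N-1$, take the first $\lceil s/2\rceil$ rows of $g_1$ and the first $N-1-\lfloor s/2\rfloor$ rows of $g_2$. If $s$ is even, delete the last column of $g_1$; if $s$ is odd, append a zero column to $g_2$. Let $D_s(g)$ be the determinant of the resulting square matrix, rescaled so that $D_s(z)=1$.

The quotient $D_s/D_{s-1}$ is right $H$-invariant. On the left, it transforms by the $r$-th diagonal entry of the first factor if $s=2r-1$, and by the inverse of the $(N-r)$-th entry of the second if $s=2r$. Hence
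\[ \Delta=\prod_{s=1}^{2N-1}(D_s/D_{s-1})^{\epsilon_s} \]
transforms by $\nu$. Let $\phi$ be the analogous monomial transforming by $\lambda$. For $j\in I$, condition \eqref{eq:inter} says that $D_1,\dots,D_{2N-2}$ occur in $\phi\Delta^j$ with non-negative exponents. So $\phi\Delta^j$ is the $H$-invariant vector in the algebraic representation of weight $\lambda+j\nu$.

Let $K'$ be a small principal congruence subgroup of $K_p$, and $\cV=(\bar B\cap K_p)K'$. On $\cV$, all the $D_s(gz)$ are units. Define a function on $K_p$, supported on $\cV$, by
\[ F(g)=\xi(g)\,\phi(gz)\,[\Delta(gz)]\in R\qquad(g\in\cV). \]
It is right invariant under $zK_{H,p}z^{-1}$ if $K_{H,p}$ is small. Its specialisation at $\kappa=x^j\chi$ is
\[ f_\kappa(g)\cdot(\phi\Delta^j)(gz),\qquad\text{where } f_\kappa(g)=1_\cV(g)\,\xi(g)\,\chi(\Delta(gz)). \]

Fix $t^{(0)}$ with $t^{(0)}U_0(t^{(0)})^{-1}\subset K'$. Let $t^{(k)}$ be the product of $t^{(0)}$ and the $t_r^k$, over all active gaps of both families. Let $R_k$ be the quotient of $R$ by the intersection of the kernels of the $\kappa\in\cX(I)$ of conductor dividing $p^k$.

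\begin{lemma}\label{lem:test}
The image of $F$ over $R_k$ lies in the completed tensor product of the modules $\cA(t^{(k)})\otimes_RR_k$ for the two families.
\end{lemma}

\begin{proof}
As spaces of functions on $U_0$, these modules are obtained by extension of scalars from saturated $\cO$-modules. The ring $R_k$ is reduced, and finite and free over $\cO$. So membership can be checked after specialising at each $\kappa$ and inverting $p$. It therefore suffices to show that $f_\kappa$ is constant on the right cosets of $t^{(k)}U_0(t^{(k)})^{-1}$.

This is clear for $1_\cV$. On $U_0$, the function $\Delta(gz)$ involves only those $D_s$ with $\epsilon_s\ne\epsilon_{s+1}$. Such a $D_s$ uses the first $r$ rows of each factor, where either $r$ is an active gap, or these are all or none of the rows. Left multiplication by $t^{(k)}U_0(t^{(k)})^{-1}$ preserves the exterior product of these rows modulo $p^k$ times the level of $K'$. Hence it preserves $\Delta(gz)$ modulo $p^k$.
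\end{proof}

\subsection{Proof of Theorem \ref{thm:key}}

\subsubsection*{The data away from $p$}

By $(*)$, there is a regularising operator $\zeta$ whose value $\zeta(\kappa)$ at the Satake parameters of $\cF_{\kappa,\ell}^\vee$ is non-zero at $\kappa_0$. This value is a Laurent polynomial in $\kappa(\ell)$.

For $v\in S$ and $g_v\in(G\times H)(\QQ_v)$, let $z_v(\kappa)$ be the value at $s=\frac12$ of $Z_v(s)/L_v(s)$ on the $g_v$-translate of the pair of new vectors. At $\kappa_0$ both local representations are irreducible, so these translates span their tensor product. By \cite[Theorem 2.7]{JPSS83} we can choose $g_v$ with $z_v(\kappa_0)\ne0$.

The function $z_v$ is rational in $\kappa(v)$, with no poles outside $\cZ$. Indeed, the new vectors are Jacquet integrals of flat sections, which are Laurent polynomials in $\kappa(v)$, divided by their values at the identity. So each coefficient of the series $Z_v/L_v$ in $v^{-s}$ is a rational function of this kind. For each of the uncountably many allowed values of $\kappa(v)$ the series is finite, so almost all its coefficients vanish identically. Moreover $z_v(\kappa)$ is algebraic for $\kappa\in\cX(I)$, since the new vectors then take algebraic values.

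\subsubsection*{The growth bound}

Map $Y$ to the product of the two locally symmetric spaces by $\iota(h)=(h,h)\,z^{-1}\prod_{v\in S}g_v$, with $z$ placed at $p$. Let $\Phi_k$ be the product of the classes of Proposition \ref{prop:fam} at level $t^{(k)}$, using the relative class for $\cE$. By Proposition \ref{prop:rel}(ii), $\iota^*\Phi_k$ is a compactly supported class of top degree. By Lemma \ref{lem:test}, we can define
\[ P_k=\varrho(t^{(k)})^{-1}\int_Y\langle\iota^*\Phi_k,F\rangle\ \in\ \varrho(t^{(k)})^{-1}R_k. \]
Lemma \ref{lem:line} gives $v_p(\varrho(t^{(k)}))=k\fh+O(1)$. So $P_k$ lifts to a measure of norm $O(p^{k\fh})$.

\subsubsection*{The interpolation formula}

Let $\kappa\in\cX(I)\smallsetminus\cZ$ have conductor dividing $p^k$. By Propositions \ref{prop:fam} and \ref{prop:rel}(iii), the number $\Omega_\cE\Omega_\cF P_k(\kappa)$ is the integral over $Y$ of the product of the Eisenstein differential forms attached to $z^{-1}f_\kappa$, with their coefficients paired by $\phi\Delta^j$. In particular it is independent of $k$, and it lies in $\Qb\cdot\Omega_\cE^\alg\Omega_\cF^\alg(\kappa)$.

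This number is a finite sum of values at $s=\frac12$ of integrals
\[ \int_{H(\QQ)\backslash H(\AA)}(\zeta\varphi)(h)\,\varphi'(h)\,|\det h|^{s-1/2}\,\mathrm dh,\qquad\varphi\in\cE_\kappa,\ \varphi'\in\cF_\kappa. \]
These are entire, since $\zeta\varphi$ decreases rapidly on $H(\QQ)\backslash H(\AA)$. By Lemma \ref{lem:const}, the constant terms of $\zeta\varphi$ along all standard maximal parabolics vanish on the mirabolic subgroup. This is all that the Fourier expansion of Piatetski-Shapiro and Shalika requires. So for $\operatorname{Re}s\gg0$ the integrals unfold, as for cusp forms, to the product of the $Z_v(s)$.

We now evaluate $Z_v/L_v$ at $s=\frac12$.
\begin{itemize}
\item At unramified primes other than $\ell$ it is $1$.
\item At $\ell$ it is $\zeta(\kappa)$, and at $v\in S$ it is $z_v(\kappa)$.
\item At $\infty$, the finite sum gives the non-zero pairing of \S\ref{sect:local}.
\item At $p$, if $K'$ is small enough, $h\mapsto f_\kappa(zhz^{-1})$ is the characteristic function of a neighbourhood of $1$ independent of $\kappa$. Also $x_i+y_k>0$ exactly when $i+k\le N$. So \eqref{eq:llss} gives a constant times $\varepsilon$ times the product of the factors $R_p$. As $\chi(-1)=(-1)^j$, the sign $\varepsilon$ is a constant times a function of $j$ determined by the $\epsilon_s$.
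\end{itemize}
Collect the Archimedean pairing, this function of $j$, and the powers of $\sqrt{-1}$ into $A(j)$. We obtain
\[ A\,\Omega_\cE\,\Omega_\cF\,P_k(\kappa)=C\,\zeta(\kappa)\prod_{v\in S}z_v(\kappa)\cdot\cL(\cE,\cF)(\kappa), \]
with $C\in\Qb^\times$ independent of $\kappa$ and $k$. This proves (ii).

For (i), multiply both sides by a non-degenerate measure which vanishes on $\cZ$, clears the poles of the $z_v$, and is non-zero at $\kappa_0$. The resulting multiples of the $P_k$ are compatible at every point of $\cX(I)$, so (D3) provides $P\in\sD_\fh$.\qed

\section{Construction of the $p$-adic $L$-function}\label{sect:final}

We return to the pair $(\pi,\sigma)$ of the introduction. It suffices to show that $\cL(\pi,\sigma)$ extends to an element of the appropriate space $\sD_h$, and that its values lie in a line. We extend $\cL(-,-)$ multiplicatively to sums in each variable.

\subsection{Filling the gaps}\label{sect:fill}

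Arrange the numbers $a_i$ and $-b_k-j$ in decreasing order, for $j\in J$. By criticality, the pattern of the two kinds of term is unchanged on reversing the list. So the empty gaps occur in mirror pairs, apart possibly from a middle one.

For each empty gap $(a_{i+1},a_i)$ take the number $\frac12-a_i$. Let $\pi^\flat$ be a sum of elementary representations with these exponents, mirror gaps being assigned to the same summand. Define $\sigma^\flat$ in the same way. Then $\pi\boxplus\sigma^\flat$ and $(\sigma\boxplus\pi^\flat)$ are nested and interlace when $0\in J$. Here we may have to twist the two sums by $|\cdot|^{1/2}$ and $|\cdot|^{-1/2}$, which changes neither the $L$-values nor the slopes.

The sum of larger rank will play the role of $\cE$ in \S\ref{sect:int}. If $n\ne m$, we need it to contain whichever of $\pi,\sigma$ has the larger rank. If it does not, we add to the other sum an elementary representation of $\GL_2$ whose exponents lie far outside all the others. We count this as part of its summand $\pi^\flat$ or $\sigma^\flat$.

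When the relevant empty gaps have width at least $2$, the construction gives
\begin{equation}\label{eq:window}
[0,\delta_\pi-1]\cap\ZZ\subseteq J(\pi,\theta),\qquad[0,\delta_\sigma-1]\cap\ZZ\subseteq J(\theta',\sigma),
\end{equation}
for all summands $\theta$ of $\pi^\flat$ and $\theta'$ of $\sigma^\flat$, with $0$ strictly to the left of the centre in each case. We choose the extra summand so that it has these properties too. Here and below, an infinite $\delta$ is read as a sufficiently large integer.

Counting the elements of $\cY$ by rows and by columns shows that
\begin{equation}\label{eq:h}
h=\sum_kh_{i(k)}(\pi)+\sum_ih_{k(i)}(\sigma),
\end{equation}
where $i(k)$ is the index of the gap of $\pi$ containing $-b_k-j$ (or $0$ or $n$), and similarly for $k(i)$.

In each argument below, we first choose all the auxiliary elementary representations, and then the set $S$ and the prime $\ell$. If $n=m$, we take $\ell$ as in Lemma \ref{lem:ell}. Finally, we twist the auxiliary representations one at a time by very ramified characters in $\cX(\{0\})$.

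This puts them in general position. For auxiliary pairs not involving a variable character, it also makes $\cL(\theta,\theta')(1)$ non-zero, by Lemma \ref{lem:elem}, and excludes \emph{coincidences}. By a coincidence we mean a pair of Satake parameters at $\ell$, one from each sum, with product $\ell^{\pm1/2}$.

\begin{lemma}\label{lem:star}
Condition $(*)$ holds at any point where the only coincidences are between the summands which are twists of $\pi$ and of $\sigma$.
\end{lemma}

\begin{proof}
If it failed, the Satake parameters of a twist of whichever of $\pi,\sigma$ lies in the larger sum would be contained in those of the dual of the other. This is excluded by the ranks if $n\ne m$, and by Lemma \ref{lem:ell} if $n=m$.
\end{proof}

\subsection{Proof of Theorem \ref{thmB}}

We prove the theorem first for $\sigma$ elementary, of any weight, and then for $\sigma$ ordinary of regular weight. The two arguments are the same, except that the second uses the result of the first in Step 1.

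Suppose to begin with that $|I|\le\delta_\sigma$. After twisting $\sigma$, we may assume $0\in I\subseteq[0,\delta_\sigma-1]$. Consider
\[ \cF_\kappa=(\sigma\otimes\hk)\boxplus\pi^\flat,\qquad\cE^\eta=(\pi\otimes\he)\boxplus\sigma^\flat\quad(\eta\in\cX(\{0\})). \]
The first is an ordinary family over $I$. For almost all $\eta$, the second is a rigid family with all $e_i=0$. They interlace, and we apply Theorem \ref{thm:key} to them in whichever order their ranks dictate. The active gaps of $\cE^\eta$ are those containing a number $-b_k-j$, so \eqref{eq:h} gives $\fh=h$.

\subsubsection*{Step 1: the auxiliary factors}

Call a function on $\cX(I)$ \emph{good} if it extends to a non-degenerate measure and takes its values in a line. We claim that $\cL(\sigma^\flat,\sigma)$ is good. We also claim that there is a sum $\cE^0$ of elementary representations, of the same rank as $\cE^\eta$ and interlacing $\cF$, with $\cL(\cE^0,\sigma)$ good.

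If $\sigma$ is elementary, take $\cE^0=\pi^0\boxplus\sigma^\flat$ and apply Lemma \ref{lem:elem}.

Now let $\sigma$ be ordinary of regular weight. For elementary $\theta$, we apply the case already proved to the pair $(\sigma,\theta)$, for which $h=0$. If $\theta$ is a summand of $\sigma^\flat$, then $\delta_\theta=\infty$; if it is a summand of $\pi^0$, then $\delta_\theta\ge\delta_\pi\ge2$. In both cases $\cL(\theta,\sigma)$ is a measure on its entire critical range, with values in a line. By Lemma \ref{lem:nv}, this measure is non-degenerate if there is a non-central critical point. By \eqref{eq:window} this proves the claim for $\sigma^\flat$. If $|J|\ge2$, it also shows that $\cE^0=\pi^0\boxplus\sigma^\flat$ works.

Suppose finally that $J=\{0\}$, and put $c=b_1+b_m=-(a_1+a_n)$. Let $y_1>\dots>y_M$ be the exponents of $\cF$. Since $0$ is to the left of the centre in \eqref{eq:window}, we have $y_r+y_{M+1-r}\le c$, with equality only for the exponents of $\sigma$. Give $\cE^0$ the exponents $-u_r$, where $u_r=y_{r+1}+\frac12$ for $1\le r<M$. Then
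\[ u_r+u_{M-r}=y_{r+1}+y_{M+1-r}+1\le\min(y_r+y_{M+1-r},\ y_{r+1}+y_{M-r})\le c. \]
Equality would force $y_r$ and $y_{r+1}$ to be exponents of $\sigma$ differing by $1$, which is excluded. So $0$ is non-central for every summand of $\cE^0$ paired with $\sigma$. If $\cE^0$ is to have rank $M+1$, we add a far-away summand for which $0$ is also non-central. The elementary case with $I=\{0\}$, together with Lemma \ref{lem:nv}, shows that $\cL(\cE^0,\sigma)$ is good.

If $\cE^0$ has odd rank, we choose the parity of its character so that it has the same sign as $\cE^\eta$. The same classes for $\cF$ are then used in both pairings.

\subsubsection*{Step 2: the period of the ordinary family}

The function $\cL(\cE^0,\cF)$ is a non-zero constant times $\cL(\cE^0,\sigma)$, so it is good. Apply Theorem \ref{thm:key} to this pair, for which $\fh=0$ and $(*)$ holds at almost all points. We find that $A\Omega_\cF$ agrees almost everywhere with a quotient of non-degenerate measures, and that almost all values of $A\Omega_\cF^\alg$ lie in a line. The function $A$ is the same for $\cE^0$ and for all the $\cE^\eta$, except when $|J|=1$, in which case it is constant for each of them.

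Combining this with Step 1, there are non-degenerate measures $f_0$ and $f_1$, \emph{independent of $\eta$}, with the following properties. The measure $f_0$ vanishes on $\cZ_\cF$, and $f_1$ vanishes at the zeros of $f_0$. Away from these zeros,
\[ A\,\Omega_\cF/\cL(\sigma^\flat,\sigma)=f_1/f_0, \]
and the values of $A\,\Omega^\alg_\cF/\cL(\sigma^\flat,\sigma)$ lie in a line.

\subsubsection*{Step 3: removing the denominators}

Write $\cL=\cL(\pi,\sigma)$. We have
\[ \cL(\cE^\eta,\cF)(\kappa)=\cL(\kappa\eta)\cdot\cL(\sigma^\flat,\sigma)(\kappa)\cdot\cL(\pi,\pi^\flat)(\eta)\cdot\cL(\sigma^\flat,\pi^\flat)(1). \]
The last two factors are independent of $\kappa$. They are non-zero for almost all $\eta$, by Lemma \ref{lem:nv} and our choices.

Let $\kappa_1$ be any point of $\cW$, and put $\kappa_0=\kappa_1\eta^{-1}$. For almost all $\eta$ we have $f_0(\kappa_0)\ne0$. Since $\ell$ generates an open subgroup of $\Gamma$, the map $\eta\mapsto\eta(\ell)$ has finite fibres. So for almost all $\eta$ there are no coincidences at $\kappa_0$ involving an auxiliary summand, and $(*)$ holds by Lemma \ref{lem:star}.

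For such $\eta$, Theorem \ref{thm:key}(i) shows that $f_0(\kappa)f(\kappa)\cL(\kappa\eta)$ is a constant multiple of $f_1P$ on $\cX(I)$, where $f(\kappa_0)\ne0$ and $P\in\sD_h$. Translating by $\eta$, we see that the ideal
\[ \{g\in\sD_0:\ g\cdot\cL|_{\cX(I)}\text{ extends to an element of }\sD_h\} \]
has an element not vanishing at $\kappa_1$. As $\kappa_1$ was arbitrary, this is the unit ideal. So $\cL|_{\cX(I)}$ extends to an element of $\sD_h$.

Given two points of $\cX(I)$, we can choose a single $\eta$ which works for both. Theorem \ref{thm:key}(ii) then shows that the two values of $\cL$ lie in a common line. This settles the case $|I|\le\delta_\sigma$.

\subsubsection*{Step 4: gluing}

Suppose $|I|>\delta_\sigma$ and $h<\delta_\sigma-1$. We have a distribution for each subinterval of length $\delta_\sigma$. Consecutive subintervals share $\delta_\sigma-1>h$ points, so these distributions coincide by (D2). If the common distribution is non-zero, it has a non-zero value over each overlap, again by (D2). So the lines coincide as well.\qed

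\subsection{Proof of Theorem \ref{thmC}}

Put $\delta=\min(\delta_\pi,\delta_\sigma)$ and $\cL=\cL(\pi,\sigma)$. Apply the elementary case of Theorem \ref{thmB} to $(\pi,\theta)$ for each summand $\theta$ of $\pi^\flat$, and to $(\sigma,\theta')$ for each summand $\theta'$ of $\sigma^\flat$. In these pairs the elementary member has no empty gap, and by \eqref{eq:h} the orders add up to $h^\circ$. Hence
\[ \cL(\pi,\pi^\flat)\,\cL(\sigma^\flat,\sigma) \]
is given on $\cX([0,\delta-1])$ by some $Q\in\sD_{h^\circ}$, and has values in a line. By \eqref{eq:window} and Lemma \ref{lem:nv}, $Q$ is non-degenerate. Write $Q_\eta(\kappa)=Q(\kappa\eta)$.

\subsubsection*{Step 1: a multiple of $\cL$}

Let $w$ be the least integer greater than $h+2h^\circ$. The hypotheses give
\[ w\le|J|,\qquad w\le\delta-1,\qquad\delta-w+1>h^\circ. \]
For $u\in\ZZ$ let $I_u=J\cap[u,u+\delta-1]$. We consider only those $u$ with $|I_u|\ge w$; they form a finite interval. For almost all $\eta\in\cX(\{-u\})$, the sums
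\[ \pi\boxplus(\sigma^\flat\otimes\he)\qquad\text{and}\qquad\big(\sigma\boxplus(\pi^\flat\otimes\he)\big)\otimes\hk \]
are interlacing rigid families over $I_u$. All their gaps are active, so $\fh=h+h^\circ$ by \eqref{eq:h}. Up to a constant, their product of $L$-values is
\[ \cL(\kappa)\,Q_\eta(\kappa)\,\cL(\sigma^\flat,\pi^\flat)(\kappa\eta^2). \]

Here the function $A$ is constant. To see this, apply Theorem \ref{thm:key} and Lemma \ref{lem:elem} to sums of elementary representations with the same Archimedean components. They show that $A$ agrees almost everywhere with a quotient of measures. That quotient is constant on almost all of $\cX(\{j\})$ for a fixed $j$, so it is constant.

The factor $\cL(\sigma^\flat,\pi^\flat)$ is a non-degenerate measure by Lemma \ref{lem:elem}, and we absorb it into $f$. Given $\kappa_0\in\cW$, Lemma \ref{lem:star} shows that $(*)$ holds at $\kappa_0$ for almost all $\eta$. So for almost all $\eta$, Theorem \ref{thm:key} gives a non-degenerate measure $f$ with $f(\kappa_0)\ne0$, and $P\in\sD_{h+h^\circ}$, such that
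\begin{equation}\label{eq:mult}
f\,Q_\eta\,\cL=P\qquad\text{on }\cX(I_u).
\end{equation}

\subsubsection*{Step 2: independence of choices}

The meromorphic function $M=P/(fQ_\eta)$ does not depend on $(u,\eta,f,P)$. Indeed, let $(u',\eta',f',P')$ be another choice with $|u-u'|\le1$. Then $I_u\cap I_{u'}$ is one of these two intervals, or has $\delta-1$ elements; so it has at least $w$ elements. The function
\[ Pf'Q_{\eta'}-P'fQ_\eta \]
has order $h+2h^\circ<w$ and vanishes on $\cX(I_u\cap I_{u'})$. By (D2) it is zero.

\subsubsection*{Step 3: absence of poles}

Let $\kappa_0\in\cW$. Choose an interval $I\subseteq J$ of length $w$, with $\kappa_0\in\cX(I)$ if $\kappa_0\in\cX(J)$. There are $\delta-w+1>h^\circ$ consecutive integers $u$ with $I\subseteq I_u$. Apply (D2) to the non-zero function $\eta\mapsto Q(\kappa_0\eta)$, which has order $h^\circ$. For one of these $u$, there are infinitely many $\eta\in\cX(\{-u\})$ with $Q_\eta(\kappa_0)\ne0$.

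So we can arrange that $fQ_\eta$ is non-zero at $\kappa_0$ in \eqref{eq:mult}. Then $M$ is regular at $\kappa_0$, and $M(\kappa_0)=\cL(\kappa_0)$ if $\kappa_0\in\cX(J)$. Thus $M$ is analytic and extends $\cL$. By (D1) it lies in $\sD_{h+h^\circ}$.

\subsubsection*{Step 4: algebraicity}

We may assume $M\ne0$. For each choice in \eqref{eq:mult}, Theorem \ref{thm:key}(ii) shows that the values of $\cL$, at the points of $\cX(I_u)$ where $(*)$ holds and $fQ_\eta\ne0$, lie in a line. By Step 3, every point of $\cX(J)$ is covered by some choice.

For two choices as in Step 2, the function $MfQ_\eta f'Q_{\eta'}=Pf'Q_{\eta'}$ is non-zero and has order less than $w$. So it is non-zero at infinitely many points of $\cX(I_u\cap I_{u'})$, and the two lines are equal.\qed

\subsection{The $\GSp_4\times\GL_m$ $L$-function}

We now deduce Theorem \ref{thmA}. The transfer $\pi$ of $\Pi$ to $\GL_4$ is either cuspidal, or a sum of two cuspidal representations of $\GL_2$ of weights $r_1+r_2+4$ and $r_1-r_2+2$ \cite[\S5.1]{LPSZ}. Its exponents are
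\[ \pm\tfrac{r_1+r_2+3}2,\qquad\pm\tfrac{r_1-r_2+1}2. \]
By \cite[\S5.5]{LPSZ}, we have $\alpha_{\mathrm{Kl}}=p^{r_1+2}\alpha_1(p)\alpha_2(p)$ for an ordering of the Satake parameters with $\alpha_1\alpha_4=\alpha_2\alpha_3$ equal to the central character of $\Pi_p$. For this refinement, $h_2(\pi)=v_p(\alpha_{\mathrm{Kl}})$.

Suppose $\pi$ is cuspidal, and pair it with $\sigma\otimes|\cdot|^{-d/2}$. Then $J=[0,d]$, and all the numbers $-b_k-j$ for this pair lie in the middle gap of $\pi$. Therefore
\[ \delta_\pi=r_2+1\ge2,\qquad\delta_\sigma=\delta,\qquad h=m\,v_p(\alpha_{\mathrm{Kl}}). \]
Theorem \ref{thmB} with $I=J$ gives the result, since $(\sqrt{-1})^{2jm}=(-1)^{jm}$.

Otherwise, $\alpha_1$ and $\alpha_2$ define refinements of the two $\GL_2$ summands, whose slopes add up to $v_p(\alpha_{\mathrm{Kl}})$. We apply Theorem \ref{thmB} to each summand with $I=[0,d]$, and multiply the two distributions.\qed

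\begin{thebibliography}{JPSS83}

\bibitem[AV]{AV} Y.~Amice and J.~V\'elu, \emph{Distributions $p$-adiques associ\'ees aux s\'eries de Hecke}, Ast\'erisque \textbf{24--25} (1975).

\bibitem[BDW]{BDW} D.~Barrera Salazar, M.~Dimitrov and C.~Williams, \emph{On $p$-adic $L$-functions for $\GL_{2n}$ in finite slope Shalika families}, arXiv:2103.10907.

\bibitem[Bo]{Bo} A.~Borel, \emph{Stable real cohomology of arithmetic groups II}, in Manifolds and Lie groups, Progr. Math. \textbf{14} (1981).

\bibitem[BW]{BW} A.~Borel and N.~Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., AMS, 2000.

\bibitem[Ch]{Ch} S.-Y.~Chen, \emph{Algebraicity of ratios of Rankin--Selberg $L$-functions and applications to Deligne's conjecture}, arXiv:2205.15382.

\bibitem[CPR]{CPR} J.~Coates and B.~Perrin-Riou, \emph{On $p$-adic $L$-functions attached to motives over $\QQ$}, Adv. Stud. Pure Math. \textbf{17} (1989).

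\bibitem[Co]{Co} P.~Colmez, \emph{Fonctions d'une variable $p$-adique}, Ast\'erisque \textbf{330} (2010).

\bibitem[DR]{DR} X.~Dimitrakopoulou and R.~Rockwood, \emph{Finite-slope $p$-adic $L$-functions for $\GL_3$}, arXiv:2609.39539.

\bibitem[DJR]{DJR} M.~Dimitrov, F.~Januszewski and A.~Raghuram, \emph{$L$-functions of $\GL_{2n}$: $p$-adic properties and non-vanishing of twists}, Compos. Math. \textbf{156} (2020).

\bibitem[Fr]{Fr} J.~Franke, \emph{Harmonic analysis in weighted $L_2$-spaces}, Ann. Sci. \'ENS \textbf{31} (1998).

\bibitem[FS]{FS} J.~Franke and J.~Schwermer, \emph{A decomposition of spaces of automorphic forms, and the Eisenstein cohomology of arithmetic groups}, Math. Ann. \textbf{311} (1998).

\bibitem[GR]{GR} A.~Graham and R.~Rockwood, \emph{Nearly higher Coleman theory and $p$-adic $L$-functions for $\GSp(4)\times\GL(2)$ and $\GSp(4)\times\GL(2)\times\GL(2)$}, arXiv:2411.04559.

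\bibitem[Hi]{Hi} H.~Hida, \emph{Control theorems of $p$-nearly ordinary cohomology groups for $\mathrm{SL}(n)$}, Bull. Soc. Math. France \textbf{123} (1995).

\bibitem[JPSS81]{JPSS81} H.~Jacquet, I.~Piatetski-Shapiro and J.~Shalika, \emph{Conducteur des repr\'esentations du groupe lin\'eaire}, Math. Ann. \textbf{256} (1981).

\bibitem[JPSS83]{JPSS83} H.~Jacquet, I.~Piatetski-Shapiro and J.~Shalika, \emph{Rankin--Selberg convolutions}, Amer. J. Math. \textbf{105} (1983).

\bibitem[JS]{JS} H.~Jacquet and J.~Shalika, \emph{On Euler products and the classification of automorphic representations I, II}, Amer. J. Math. \textbf{103} (1981).

\bibitem[Ja]{Ja} F.~Januszewski, \emph{$p$-adic $L$-functions for Rankin--Selberg convolutions over number fields}, arXiv:1501.04444.

\bibitem[JLS]{JLS} Y.~Jin, D.~Liu and B.~Sun, \emph{Archimedean period relations for Rankin--Selberg convolutions}, Adv. Math. \textbf{478} (2025), 110393.

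\bibitem[KMS]{KMS} D.~Kazhdan, B.~Mazur and C.-G.~Schmidt, \emph{Relative modular symbols and Rankin--Selberg convolutions}, J. reine angew. Math. \textbf{519} (2000).

\bibitem[LLSS]{LLSS} J.-S.~Li, D.~Liu, F.~Su and B.~Sun, \emph{Rankin--Selberg convolutions for $\GL(n)\times\GL(n)$ and $\GL(n)\times\GL(n-1)$ for principal series representations}, Sci. China Math. \textbf{66} (2023).

\bibitem[DL]{DL} D.~Liu, \emph{Eisenstein--Kronecker classes and $p$-adic Rankin--Selberg $L$-functions}, arXiv:2612.50575.

\bibitem[LS]{LS} D.~Liu and B.~Sun, \emph{Relative completed cohomologies and modular symbols}, preprint.

\bibitem[ZL]{ZL} Z.~Liu, \emph{$p$-adic $L$-functions for $\GSp(4)\times\GL(2)$, I and II}, arXiv:2308.08533 and 2406.05847.

\bibitem[LPSZ]{LPSZ} D.~Loeffler, V.~Pilloni, C.~Skinner and S.~L.~Zerbes, \emph{Higher Hida theory and $p$-adic $L$-functions for $\GSp_4$}, Duke Math. J. \textbf{170} (2021).

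\bibitem[LW]{LW} D.~Loeffler and C.~Williams, \emph{$P$-adic $L$-functions for $\GL(3)$}, arXiv:2111.04535.

\bibitem[LZ]{LZ} D.~Loeffler and S.~L.~Zerbes, \emph{On the Bloch--Kato conjecture for $\GSp(4)\times\GL(2)$}, arXiv:2106.14511.

\bibitem[Ma]{Ma} J.~Mahnkopf, \emph{Eisenstein cohomology and the construction of $p$-adic analytic $L$-functions}, Compos. Math. \textbf{124} (2000).

\bibitem[MTT]{MTT} B.~Mazur, J.~Tate and J.~Teitelbaum, \emph{On $p$-adic analogues of the conjectures of Birch and Swinnerton-Dyer}, Invent. Math. \textbf{84} (1986).

\bibitem[MW89]{MW89} C.~M{\oe}glin and J.-L.~Waldspurger, \emph{Le spectre r\'esiduel de $\GL(n)$}, Ann. Sci. \'ENS \textbf{22} (1989).

\bibitem[MW95]{MW95} C.~M{\oe}glin and J.-L.~Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Univ. Press, 1995.

\bibitem[Pa]{Pa} A.~Panchishkin, \emph{Motives over totally real fields and $p$-adic $L$-functions}, Ann. Inst. Fourier \textbf{44} (1994).

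\bibitem[Ro]{Ro} D.~Rohrlich, \emph{$L$-functions and division towers}, Math. Ann. \textbf{281} (1988).

\bibitem[Sh]{Sh} F.~Shahidi, \emph{On certain $L$-functions}, Amer. J. Math. \textbf{103} (1981).

\bibitem[St]{St} G.~Stevens, \emph{The Eisenstein measure and real quadratic fields}, in Th\'eorie des nombres (Qu\'ebec, 1987), de Gruyter, 1989.

\bibitem[Vi]{Vi} M.~Vishik, \emph{Non-archimedean measures connected with Dirichlet series}, Mat. Sb. \textbf{99} (1976).

\end{thebibliography}

\end{document}
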